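# Generic diffusion along normally hyperbolic manifolds without transition chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gidea and Robinson constructed orbits that follow transition chains of invariant circles, and Aubry–Mather sets, in a normally hyperbolic annulus carrying a twist map. We show that for generic symplectic maps with a homoclinic channel over the region considered, no chain, gap or twist hypothesis is needed. If the normally hyperbolic manifold is closed, or the region is confined by invariant walls, every bi-infinite sequence of inner orbit segments is shadowed with arbitrary precision. Without confinement, orbits generically escape from every compact set covered by the channel. Both results hold in every dimension. The map need not be close to an integrable map or to a product.

## 1. Introduction

### 1.1 Setting

Let $f$ be a $C^r$ symplectic diffeomorphism of a smooth symplectic manifold $(M,\omega)$, with $4\le r\le\infty$. Let $\Lambda$ be a connected invariant submanifold of dimension $d\ge2$, and put $g=f|_\Lambda$. Either $\Lambda$ is compact, possibly with boundary, or it is noncompact with bounded geometry and uniform bounds as in [El].

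We assume that $\Lambda$ is 3-normally hyperbolic. That is, there is an invariant splitting $TM|_\Lambda=T\Lambda\oplus E^s\oplus E^u$ such that, for $n\geq0$,
$$\|Df^n|_{E^s}\|,\ \|Df^{-n}|_{E^u}\|\le C\lambda^n,\qquad \|Dg^{\pm n}\|\le C\mu^n,\qquad \mu\ge1,\quad \lambda\mu^3<1 .$$

We use the following standard facts [HPS, Fe, DLS].

- The manifolds $\Lambda$, $W^s(\Lambda)$ and $W^u(\Lambda)$ are $C^3$.
- $W^{s}(\Lambda)$ and $W^u(\Lambda)$ are invariantly foliated by the $C^r$ strong fibres $W^{s}(x)$ and $W^u(x)$, $x\in\Lambda$.
- The projections along the fibres, $\Omega^+:W^s(\Lambda)\to\Lambda$ and $\Omega^-:W^u(\Lambda)\to\Lambda$, are $C^2$ submersions.
- Compact pieces of these objects depend continuously on $f$, in the $C^1$ topology, as long as $\Lambda$ persists. It does persist if $\partial\Lambda=\emptyset$.

Write $z^\pm=\Omega^\pm(z)$. A homoclinic point $z\notin\Lambda$ with $z^\pm\in\operatorname{int}\Lambda$ is *transverse* if
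$$T_zW^u(z^-)\oplus T_zW^s(\Lambda)=T_zM .$$
A *channel* over an open set $D\subset\operatorname{int}\Lambda$ is a family of transverse homoclinic points $\zeta(x)\in W^u(x)$, $x\in D$, such that:

- $\zeta$ is $C^2$ as a map into each of $W^u(\Lambda)$ and $W^s(\Lambda)$;
- the *scattering map* $S=\Omega^+\circ\zeta$ is injective;
- $\zeta(D)$ is disjoint from its iterates.

The last condition is automatic after shrinking $D$ around a connected compact invariant set $A$. Indeed, for $j\neq0$ the set $\{x\in A: f^j\zeta(x)=\zeta(g^jx)\}$ is open and closed in $A$. It is not all of $A$, since the iterates of $\zeta(A)$ converge to $\Lambda$.

### 1.2 Previous results

Gidea and Robinson [GR, Theorem 2.1] take $\Lambda$ to be an annulus and $g$ an area-preserving twist map. They assume a sequence of invariant circles grouped into transition chains. The inner circles of each chain are transitive and are accumulated from both sides by other circles, and successive chains are separated by Birkhoff zones or similar gaps. They obtain an orbit that passes close to all these circles. It also follows prescribed Aubry–Mather sets in the gaps, in the sense of cyclic order.

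The strongest related results that I know are these.

- Gidea, de la Llave and Seara [GLS] shadow finite orbits of scattering maps, assuming only recurrence of $g$. They deduce diffusion in any dimension for nearly integrable systems, where the scattering map approximates a flow.
- Gidea and Marco [GM] obtain orbits passing near all essential circles of a chain of cylinders. They assume that the two-dimensional inner map is a tilt map and that local homoclinic maps split each circle.
- Gelfreich and Turaev [GT] prove generic drift far from integrability. For a two-dimensional cylinder with twist and with a channel over a sub-annulus, an open dense set of analytic maps has orbits joining neighbourhoods of the two ends of the sub-annulus. The underlying theory of iterated function systems [Mo, LC, KN] is two-dimensional.
- Nassiri and Pujals [NP] construct open sets of maps with large robustly transitive sets, accumulating on certain direct products.
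- Paradela [P1] obtains a mixing lamination with a dense central projection for typical small analytic unfoldings of a direct product. The central factor must have a nondegenerate elliptic fixed point, and the domination and pinching exponents depend on $d$. In [P2] he proves ergodicity in this setting for $d=2$, and lists removal of the product structure among the possible extensions.

### 1.3 New results

For the first theorem, let $\Lambda$ be compact and assume:

**(H)** There is a smooth function $\varrho$ on $M$ such that $M_0=\{\varrho>0\}$ is $f$-invariant and $0$ is a regular value of $\varrho|_\Lambda$. The set $A=\Lambda\cap\{\varrho\ge0\}$ is nonempty, connected, and contained in the domain of a channel.

The choice $\varrho\equiv1$ means that $\Lambda$ is closed and has a channel over all of it. Other choices allow $A$ to be, for example, an annulus.

Let $\mathcal X$ be a sufficiently small neighbourhood of $f$, in the compact-open $C^r$ topology, in one of two Baire spaces:

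1. If $\varrho\equiv1$, the space of all $C^r$ symplectic diffeomorphisms. Here $\Lambda$, $A$ and $g$ denote the continuations.
2. For any $\varrho$, the closure of the set of maps $f\circ\varphi$, where $\varphi$ is generated by a Hamiltonian compactly supported in $M_0\setminus\Lambda$. All these maps have the same $\Lambda$ and the same $g$.

**Theorem A (all itineraries).** *For $\tilde f$ in a residual subset of $\mathcal X$ the following holds. Given any points $x_i\in A$, numbers $\epsilon_i>0$ and integers $n_i\ge0$, $i\in\mathbb Z$, there are $z\in M$ and integers $N_i$ with $N_{i+1}>N_i+n_i$ such that*
$$\operatorname{dist}\big(\tilde f^{N_i+j}(z),\,g^j(x_i)\big)<\epsilon_i\qquad(i\in\mathbb Z,\ 0\le j\le n_i).$$
*In particular, the closure of a single orbit contains $A$.*

Suppose $A$ contains an invariant twist annulus. Choosing the $x_i$ on circles and Aubry–Mather sets gives both conclusions of [GR, Theorem 2.1] for every sequence of such sets, in any order, with none of the hypotheses (A5)–(A7) of that paper. The Aubry–Mather sets are shadowed in distance, which the last remark of [GR, §4] leaves open. The cyclic-order inequalities follow by taking $w<x_i<\bar w$ in the lifted set and $\epsilon_i$ small. Points inside elliptic islands are visited as well.

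Without confinement we obtain drift, again in every dimension.

**Theorem B (escape).** *Let $K\ne\Lambda$ be a compact subset of the domain of a channel. Let $\mathcal O\subset M$ be an open set meeting $K$, and let $\epsilon>0$. There are Hamiltonian diffeomorphisms $\varphi$, compactly supported in $M\setminus\Lambda$ and arbitrarily $C^r$-close to the identity, such that an orbit of $f\circ\varphi$ passes through $\mathcal O$ and later comes within $\epsilon$ of $\Lambda\setminus K$.*

On an unconfined annulus we can prescribe the circles visited, without twist.

**Theorem C (annuli).** *Let $f$ be exact symplectic, $\Lambda$ a compact annulus, and $g$ isotopic to the identity. Let $A$ be a closed invariant essential sub-annulus in the domain of a channel, with $S|_A$ homotopic to the inclusion. Let $A'\subset\operatorname{int}A$ be a closed essential sub-annulus with $S(A')\subset\operatorname{int}A$. Let $T_1,\dots,T_k\subset\operatorname{int}A'$ be essential invariant circles, with $g$ transitive on $T_2,\dots,T_{k-1}$.*

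*Then for every $\epsilon>0$ there are $\varphi$ as in Theorem B such that an orbit of $f\circ\varphi$ passes within $\epsilon$ of $T_1,\dots,T_k$ in this order.*

The conclusions of Theorems B and C are open conditions. They therefore hold on an open dense subset of any open set of maps in which the hypotheses persist.

For example, multiply an integrable map of $\mathbb T^k\times\mathbb R^k$, with uniformly bounded derivatives, by a symplectic map of a closed manifold having a transverse homoclinic point to a hyperbolic fixed point. By Theorem B, drift of the action by a prescribed amount is open and dense in a full neighbourhood of the product. No nondegeneracy of the frequency map is needed.

**Scope.** In the smooth category, these theorems remove the dimension and twist restrictions of [GT]. Theorem A gives dense orbit closures as in [NP, P1] with no product structure, periodic point, pinching or small parameter.

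They are genericity theorems for symplectic maps, and the channel must cover the region considered. They do not contain [GR, Theorem 2.1] for an individual map with a small channel. They also do not give the analytic or robust transitivity statements of [GT, NP, P1].

### 1.4 Method

As in [GT], we perturb secondary channels, whose orbits make two excursions separated by $n$ iterates. We show that these can be perturbed independently, by amounts exponentially small in $n$ (§3).

The main new step is §4, where the perturbations are chosen at random. Words in the resulting scattering maps spread a point over a set of positive dimension. Each further random map increases this dimension by a definite factor, until we obtain a Hilbert–Schmidt averaging operator. Finitely many more maps then force every invariant set to be locally trivial.

## 2. Gluing homoclinic orbits

We first recall the symplectic properties of scattering maps [DLS]. Let $v$ be tangent to a stable fibre and $w$ tangent to $W^s(\Lambda)$. Then $\omega(v,w)=\omega(Df^nv,Df^nw)\to0$, because $\lambda\mu<1$. The same holds for unstable fibres.

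Hence $\Lambda$ is symplectic, $\dim E^s=\dim E^u$, and the tangent spaces of the fibres are the $\omega$-orthogonals of $TW^{s}(\Lambda)$ and $TW^u(\Lambda)$. Since $\omega$ is closed,
$$\omega|_{W^s(\Lambda)}=(\Omega^+)^*\omega|_\Lambda,\qquad \omega|_{W^u(\Lambda)}=(\Omega^-)^*\omega|_\Lambda. \tag{1}$$
So scattering maps are symplectic and preserve the Liouville measure $m$ of $\Lambda$.

Taking orthogonals shows that transversality is unchanged when $f$ is replaced by $f^{-1}$. By the implicit function theorem, every transverse homoclinic point lies in a small channel.

Fix $\theta$ with $\lambda\mu<\theta<\mu^{-2}$. The next lemma rests on a quantitative inclination lemma (compare [Sa]).

**Lemma 2.1.** *Let $\zeta_1,\zeta_2$ be channels, let $S_1$ be the scattering map of $\zeta_1$, and let $K_1,K_2$ be compact subsets of their domains. For all large $n$, and all $x\in K_1$ with $y:=g^nS_1(x)\in K_2$, there is a transverse homoclinic point $z_n(x)\in W^u(x)$, continuous in $x$. Uniformly in $n$ and $x$:*

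1. *$z_n(x)$ is within $C\theta^n$ of $\zeta_1(x)$ in $W^u(x)$, and $f^nz_n(x)$ is within $C\theta^n$ of $\zeta_2(y)$ in $W^s(\Lambda)$;*
2. *at $f^nz_n(x)$, the angle between the unstable fibre and $W^s(\Lambda)$ is bounded below;*
3. *$\operatorname{dist}(f^jz_n(x),\Lambda)\le C(\theta^{|j|}+\theta^{|j-n|})$ for all $j\in\mathbb Z$.*

*Proof.* Enlarge $\lambda,\mu$ slightly and use adapted norms. At each point of $\Lambda$ take a uniformly $C^2$ chart $(u,v)\in E^u\times(T\Lambda\oplus E^s)$, tangent to the identity, in which the local unstable fibre of that point is $\{v=0\}$.

In these charts $f=(F^u,F^v)$ satisfies $F^v(u,0)=0$. On a ball of radius $O(\delta)$,
$$\|(\partial_uF^u)^{-1}\|\le\lambda+C\delta,\quad \|\partial_vF^u\|\le C\delta,\quad \|\partial_vF^v\|\le\mu+C\delta,\quad \|\partial_uF^v\|\le C|v| .$$

Use the charts at the points $g^jS_1(x)$. The point $p_j=f^j\zeta_1(x)$ has coordinates $O(\lambda^j)$. The fibre $W^u(x)$ is transverse to $W^s(\Lambda)$ at $p_0$, so the iterates of its tangent space approach $E^u$, uniformly on $K_1$. After a fixed number of iterates, a small disc of the fibre through $p_j$ is therefore a graph over $u$ with slope at most $1$.

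Iterate this graph. Its $u$-radius about $p_j$ grows by a factor at least $1/\theta$ at each step, and we truncate it once it reaches $\delta$. Call the resulting graphs $\Delta_j$ and their maximal slopes $\kappa_j$. On $\Delta_j$ we have $|v|\le C\lambda^j+\delta\kappa_j$. Hence
$$\kappa_{j+1}\le(\lambda\mu+C\delta)\kappa_j+C\lambda^j .$$
For small $\delta$, it follows that $\Delta_j$ is $C\theta^j$-close in $C^1$ to the local unstable fibre of $g^jS_1(x)$.

Fix $k$ so that $f^{-k}\zeta_2(y)$ lies in the unstable fibre of radius $\delta/2$ for every $y\in K_2$. The fibre $W^u(y)$ crosses the local sheet of $W^s(\Lambda)$ at $\zeta_2(y)$, with angle bounded below. So $f^k\Delta_{n-k}$ crosses this sheet at a unique nearby point, at distance $O(\theta^n)$ from $\zeta_2(y)$ and with angle bounded below. Define $f^nz_n(x)$ to be that point.

Continuity follows from local uniqueness. The remaining estimates follow from backward contraction along the $\Delta_j$ and from contraction along the fibres. ∎

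A *pseudo-orbit* is a finite sequence in $\Lambda$ in which each point is the image of the previous one under $g$ or under a scattering map. The following is the recurrence argument of [GLS, GT], arranged so that the shadowing orbit is homoclinic.

**Lemma 2.2.** *Let $\zeta_1,\dots,\zeta_k$ be channels with scattering maps $\sigma_i$. Let $x_i$ lie in the domain of $\sigma_i$, with $x_{i+1}$ on the $g$-orbit of $\sigma_i(x_i)$. Suppose recurrent points of $g$ are dense near $x_2,\dots,x_k$.*

*Then there are a transverse homoclinic point $z$ and times $0=\tau_1<\dots<\tau_k$, with arbitrarily large gaps, such that $f^{\tau_i}z$, $z^-$ and $g^{\tau_k}z^+$ are arbitrarily close to $\zeta_i(x_i)$, $x_1$ and $\sigma_k(x_k)$ respectively.*

*Proof.* For $k=1$ take $z=\zeta_1(x_1)$. Suppose $z$ works for $k-1$ with sufficient precision. Then some point $y$ of the $g$-orbit of $z^+$ is close to $x_k$. Move $z$ slightly in a channel so that $y$ is recurrent. Then $g^nz^+\to y$ along a sequence $n\to+\infty$. Apply Lemma 2.1 to that channel and $\zeta_k$, for large $n$ in this sequence. ∎

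If $\sigma_i(x_i)$ is recurrent, the forward orbit of $\zeta_i(x_i)$ accumulates on the whole $g$-orbit of $\sigma_i(x_i)$. The analogous statement holds backwards for $x_1$. When $\Lambda$ is compact, a small change of $x_1$ makes all points of a pseudo-orbit recurrent in both directions, since all the maps preserve $m$. Hence:

**Corollary 2.3.** *If $\Lambda$ is compact and a pseudo-orbit visits given open subsets of $M$ in order, then so does an orbit of $f$.*

## 3. Independent perturbations of secondary channels

Fix a channel $\zeta$ over $D$ with scattering map $S$. Let $A\subset K\subset D$ be compact sets, with $A$ invariant under $g$. Put $A_1=A\cap S^{-1}A$, and let $X\subset A_1$ be compact.

**Proposition 3.1.** *Fix a finite $r'$, a number $\eta>0$ and a neighbourhood of $\zeta(X)$. There is $L>1$ such that, for every $n$ from some arbitrarily large $n_0$ on, there are:*

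- *a ball $B_n$ about $0$ in a fixed Euclidean space;*
- *Hamiltonian diffeomorphisms $\varphi_{n,t}$, $t\in B_n$, that are $\eta$-close to the identity in $C^{r'}$;*
- *maps $h_{n,t}$ from a neighbourhood of $A_1$ to $\Lambda$.*

*The Hamiltonians are compactly supported in the given neighbourhood and off $\Lambda$, and their supports are disjoint for different $n$. Moreover:*

**(a)** *Choose any $t_n\in B_n$, and put*
$$f_N=f\circ\varphi_{n_0,t_{n_0}}\circ\dots\circ\varphi_{N,t_N},\qquad S_n=S\circ g^n\circ S\circ h_{n,t_n}.$$
*Then $S$ is a scattering map of $f_N$ near each point of $K$. For $n_0\le n\le N$, the map $g^{-n}S_n$ is a scattering map of $f_N$ near each point of $A_1$.*

**(b)** *The map $h_{n,t}(x)$ is $C^2$ in $(t,x)$. Each $h_{n,t}$ is symplectic, is injective on $A_1$, and moves points by at most $\varepsilon_n$, where $\sum\varepsilon_n<\infty$.*

**(c)** *For $x\in X$ and $t$ uniformly distributed in $B_n$, the law of $h_{n,t}(x)$ has density at most $L^n$.*

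**(d)** *For distinct $x,x'\in X$ and nonzero $v\in T_x\Lambda$, the maps*
$$t\mapsto(h_{n,t}x,h_{n,t}x')\in\Lambda^2,\qquad t\mapsto(h_{n,t}x,Dh_{n,t}(x)v)\in T\Lambda$$
*are submersions at $t=0$.*

*Proof.* Let $K^+\subset D$ be a compact neighbourhood of $K$. Apply Lemma 2.1 with $\zeta_1=\zeta_2=\zeta$ and $K_1=K_2=K^+$. Since $g^nS(A_1)\subset A$, the map $z_n$ is defined on the $c\mu^{-n}$-neighbourhood of $A_1$, for some $c>0$. The constants $L_0,L_1,\dots$ below do not depend on $n$.

*Supports.* The set $Y=\Lambda\cup\bigcup_{j\ne0}f^j\zeta(K^+)$ is at a positive distance $4\delta$ from $\zeta(K^+)$. Let $\mathcal N$ be the $\delta$-neighbourhood of $\zeta(K^+)$. By Lemma 2.1, for large $n$ the orbit of $z_n(x)$ is $\delta/2$-close to $\zeta(K^+)$ at times $0$ and $n$. At all other times it is $\delta/2$-close to $Y$.

Let $\Theta_n$ be the $L_0^{-n}$-neighbourhood of $z_n(X)$, where $L_0$ exceeds the Lipschitz constant of $f$ near these orbits. Every point of $\Theta_n$ lies in $\mathcal N$ and first returns to $\mathcal N$ at time exactly $n$. So the $\Theta_n$ are pairwise disjoint, and they miss $\Lambda$ and the orbits of $\zeta(K^+)$.

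Choose a smooth cutoff $\chi_n$ supported in $\Theta_n$ and equal to $1$ near $z_n(X)$, with $\|\chi_n\|_{C^l}\le C_lL_0^{ln}$. Embed $M$ in a Euclidean space, and let $p_t$ be the polynomial of degree at most two with coefficient vector $t$. Let $\varphi_{n,t}$ be the time-one map of the Hamiltonian $\chi_np_t$.

*Continuation.* Parametrize $W^u(x)$ near $\zeta(x)$ by $u\mapsto\gamma_x(u)$. Write the local sheet of $W^s(\Lambda)$ at $\zeta(g^nSx)$ as $\{\Xi=0\}$, with $\Xi$ a submersion. By compactness, finitely many $C^2$ choices of $\gamma$ and $\Xi$ suffice. Consider the equation
$$\Xi\big(f^n\varphi_{n,t}\gamma_x(u)\big)=0 .$$

At $t=0$ it is solved by $z_n(x)$, and by Lemma 2.1(2) the $u$-derivative there has uniformly bounded inverse. By the chain rule, all derivatives of order at most two are bounded by $L_1^n$ on a ball of radius $L_1^{-n}$ about this solution.

The implicit function theorem gives a unique nearby solution $a_t(x)\in W^u(x)$ for $|t|\le L_2^{-n}$, with derivatives of order at most two bounded by $L_2^n$. Put
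$$b_t=\varphi_{n,t}\circ a_t,\qquad \sigma_t=\Omega^+\circ b_t,\qquad h_{n,t}=(Sg^nS)^{-1}\circ g^n\sigma_t .$$
Let $B_n$ have radius $L_3^{-n}$ with $L_3$ large. This also gives the required $C^{r'}$ smallness.

*Proof of (a).* For large $L_3$, the sequence consisting of $f^ja_t(x)$ for $j\le0$ and $f^jb_t(x)$ for $j>0$ meets $\mathcal N$ only at $j=0$ and $j=n$. The point at time $n$ never returns to $\mathcal N$, so it lies in no $\Theta_{n'}$. The point $a_t(x)$ first returns at time $n$, so it lies in no $\Theta_{n'}$ with $n'\ne n$.

For $t=t_n$, this sequence is therefore an orbit of $f_N$, and only $\varphi_{n,t_n}$ acts near it. Since $f_N=f$ near $\Lambda$, it is a transverse homoclinic orbit with scattering map $\sigma_{t_n}=g^{-n}S_n$. The orbits of $\zeta(K^+)$ are unaffected.

*Proof of (b).* The maps $\sigma_t$ are symplectic by (1). By Lemma 2.1(1), $g^n\sigma_t(x)$ is within $C\theta^n$ of $Sg^nS(x)$. Thus $h_{n,t}$ is well defined, and we can take
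$$\varepsilon_n=C(\mu\theta)^n=o(\mu^{-n}).$$

On the ball of radius $c\mu^{-n}$ about $x\in A_1$, the map $h_{n,t}$ is an orientation-preserving local diffeomorphism within $\varepsilon_n$ of the identity. Its degree at $h_{n,t}(x)$ is one, so this value has exactly one preimage in the ball. Any preimage lies within $2\varepsilon_n$ of $x$. This proves injectivity.

*Proof of (d).* Differentiate at $t=0$ in a direction $\tau$, for $x$ near $X$. Then $\dot b$ is the sum of the Hamiltonian vector field of $p_\tau$ and the vector $\dot a$, which is tangent to the unstable fibre. For $w\in T_x\Lambda$, the vector $Dz_nw$ is tangent to both $W^s(\Lambda)$ and $W^u(\Lambda)$. So (1) gives
$$\omega(D\sigma_0^{-1}\dot\sigma,w)=\omega(\dot b,Dz_nw)=d(p_\tau\circ z_n)(w).$$
Hence $Dh_{n,0}^{-1}\dot h$ is the Hamiltonian vector field of $p_\tau\circ z_n$ on $\Lambda$.

Since $\Omega^-z_n=\mathrm{id}$, the map $z_n$ is an injective immersion. The functions $p_\tau\circ z_n$ therefore realize arbitrary differentials at two distinct points, and arbitrary 2-jets at one point. This proves (d).

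*Proof of (c).* The identity $\Omega^-z_n=\mathrm{id}$ also gives $|Dz_nw|\ge c|w|$ uniformly in $n$. The matrix $Dh_{n,0}$ is symplectic with at most exponential norm, so the same is true of its inverse.

Thus, for $x\in X$, the map $t\mapsto h_{n,t}(x)$ has least singular value at least $L_4^{-n}$ at $0$, and second derivatives at most $L_4^n$. Here $L_4$ does not depend on $L_3$. Take $L_3>2L_4^2$.

Slice $B_n$ by the $d$-planes orthogonal to the kernel of the derivative at $0$. On each slice the map is injective, with Jacobian at least $(L_4^{-n}/2)^d$. Integrating over the slices bounds the density by $C(L_3L_4)^{nd}$. ∎

## 4. Random volume-preserving maps

In this section we use only properties (b), (c) and (d) on the compact set $X$. We fix the parameters $t_n$ in stages and write $h_n=h_{n,t_n}$. An index is *unused* if its parameter has not yet been fixed. Parameters still unused at the end are set to $0$.

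### 4.1 Two-point estimates

**Lemma 4.1.** *For each $n$ there are a smooth probability density $\rho$, compactly supported in $B_n$, and a constant $C=C_n$ such that the random map $h=h_{n,t}$ has the following properties for distinct $x,x'\in X$.*

1. *$\operatorname{dist}(hx,hx')\le C\operatorname{dist}(x,x')$.*
2. *The law of $hx$ has density at most $C$. The law of $(hx,hx')$ has density at most $C\operatorname{dist}(x,x')^{-d}$.*
3. *On a coordinate cube in $X$, for Borel $F$ with $|F|\le1$, the function $\mathbb E\,F(hx,hx')$ is locally Lipschitz off the diagonal, with constant $C|x-x'|^{-4}$.*

*Proof.* Part 1 is clear.

For close pairs, use a chart and write $x'=x+sv$ with $|v|=1$. The map
$$t\mapsto\Big(h_{n,t}x,\ \frac{h_{n,t}(x+sv)-h_{n,t}x}{s}\Big)$$
extends to $s=0$. It depends continuously, in the $C^1$ topology, on $(x,v,s)$ in a compact set. By (d) it is a submersion at $t=0$.

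On a small ball about $0$ these maps are therefore uniform submersions. They push a bounded density supported there to uniformly bounded densities. Undoing the scaling gives part 2. Distant pairs are treated in the same way, without scaling.

For part 3, let $J=\partial_t(h_{n,t}x,h_{n,t}x')$. Its least singular value is at least $c|x-x'|$. For a unit vector $e$, the vector field
$$V(t)=J^{T}(JJ^{T})^{-1}\big(Dh_{n,t}(x)e,\,0\big)$$
has $C^1$ norm at most $C|x-x'|^{-4}$. For smooth $F$, differentiation in $x$ along $e$ gives
$$\partial_e\,\mathbb E F(hx,hx')=\int V\cdot\nabla_t\big[F(hx,hx')\big]\rho\,dt=-\int F(hx,hx')\operatorname{div}(\rho V)\,dt .$$
The same applies to $x'$. So the law of $(hx,hx')$ is locally Lipschitz in total variation, with the stated constant. ∎

### 4.2 A Hilbert–Schmidt averaging operator

On $L^2(X)$ define $U_n\psi(x)=\psi(h_nx)$ if $h_nx\in X$, and $U_n\psi(x)=0$ otherwise. Call an operator *admissible* if it is obtained from the identity and the $U_n$ with fixed parameters by products, adjoints, convex combinations and weak limits. Admissible operators preserve nonnegative functions and are contractions of $L^1$, $L^2$ and $L^\infty$.

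Say that $P$ has *reach at most $\delta$* if both of the following hold:

- $\langle P\psi,\psi'\rangle=0$ whenever the supports of $\psi,\psi'$ are more than $\delta$ apart;
- $P1=P^*1=1$ at distance more than $\delta$ from $\Lambda\setminus X$.

Reach is subadditive under products, and the other three operations preserve a bound on it. By the degree argument used in Proposition 3.1(b), $U_n$ has reach at most $2\varepsilon_n$.

**Proposition 4.2.** *Let $I=\{a,a+\ell,a+2\ell,\dots\}$ consist of unused indices. One can fix parameters with indices in $I$, leaving infinitely many of them unused, so that some admissible operator is Hilbert–Schmidt and has reach at most $C_0\sum_{n\in I}\varepsilon_n$. The constant $C_0$ depends only on $L$, $d$ and $\ell$.*

*Proof.* Normalize distances so that $\operatorname{diam}X\le1$. Let $\mathcal Q_j$ be the Voronoi partition of a maximal $2^{-j}$-separated subset of $\Lambda$. The cells meeting $X$ have diameter $O(2^{-j})$ and volume comparable to $2^{-jd}$.

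Let $\Pi_j$ be the conditional expectation onto $\mathcal Q_j$. Extend operators by zero to $L^2(\Lambda)$, and set
$$\nu_j(P)=\|P\Pi_j\|_{HS}^2=\sum_{q\in\mathcal Q_j}\frac{\|P1_q\|^2}{m(q)} .$$
Say that $P$ has *exponent $\alpha$* if $\nu_j(P)=O(2^{j(d-\alpha)})$. If an admissible $P$ has exponent $\alpha$, so does the self-adjoint admissible operator $P^*P$.

**Step 1: a positive exponent.** Put $n_i=a+2\ell i$, and choose the $t_{n_i}$ independently and uniformly. Let
$$P_N=\frac{\mathrm{Id}+U_{n_1}}2\cdots\frac{\mathrm{Id}+U_{n_N}}2 .$$
Then $P_N\psi(x)$ is the average of $\psi(wx)$ over the $2^N$ words $w=h_{n_N}^{e_N}\circ\dots\circ h_{n_1}^{e_1}$, where $e_i\in\{0,1\}$. Trajectories that leave $X$ are discarded. Consequently
$$\nu_j(P_N)\le C2^{jd}\,4^{-N}\sum_{w,w'}m\{x:\ wx\text{ and }w'x\text{ lie in the same cell of }\mathcal Q_j\}.$$

Let $k\le N$. A proportion $2^{-k}$ of the pairs $(w,w')$ agree in their first $k$ letters. Consider any other pair, and let $i\le k$ be the first letter at which they differ.

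Before that letter, the two trajectories are at a common point $y$. Its distribution is dominated by $m$, and it does not depend on $t_{n_i}$. By (c), the distribution of $(y,h_{n_i}y)$ is dominated by $L^{n_k}\,m\times m$.

The later maps are independent of this pair. They act on each coordinate injectively and preserve volume, so the domination persists. The expected measure in the sum above is thus at most $CL^{n_k}2^{-jd}$. Therefore
$$\mathbb E\,\nu_j(P_N)\le C\big(2^{jd-k}+L^{a+2\ell k}\big).$$

Choose $\alpha>0$ with $L^{4\ell\alpha}\le2^{d-2\alpha}$, and take $k=\lfloor2\alpha j\rfloor$. Then
$$\sup_N\ \mathbb E\sum_{j\le N/(2\alpha)}2^{-j(d-\alpha)}\nu_j(P_N)<\infty .$$
By Fatou's lemma, we can fix the parameters so that these sums are bounded along a subsequence of $N$. Each $\nu_j$ is weakly lower semicontinuous. A weak limit point of that subsequence therefore has exponent $\alpha$.

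**Step 2: increasing the exponent.** Let $P$ be admissible and self-adjoint. Take an unused index. Let $h$ be the corresponding random map from Lemma 4.1, and $U$ its operator. We claim that
$$\mathbb E\,\nu_j(PUP)\le C\sum_{i=0}^{j}2^{-id}\nu_i(P)^2, \tag{2}$$
with $C$ independent of $j$.

Let $p(z,\cdot)$ be the sub-Markov kernel of $P$, and put $\kappa=\int p(z,\cdot)\otimes p(z,\cdot)\,dm(z)$. This is a positive measure on $X\times X$ with marginals dominated by $m$. It satisfies $\int\psi\otimes\psi'\,d\kappa=\langle P\psi,P\psi'\rangle$. Define
$$G(y,y')=\sum_{q\in\mathcal Q_j}\frac{P1_q(y)\,P1_q(y')}{m(q)}\ \ge0 .$$
Then
$$\nu_j(PUP)=\int G(hx,hx')\,d\kappa(x,x').$$

For $q,q'\in\mathcal Q_i$ we have $\kappa(q\times q')=\langle P1_q,P1_{q'}\rangle$. By self-adjointness, we also have $\iint_{q\times q'}G=\langle\Pi_jP1_q,\Pi_jP1_{q'}\rangle$. Both quantities are at most $\frac12(\|P1_q\|^2+\|P1_{q'}\|^2)$.

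For fixed $C'$, each cell has boundedly many cells within distance $C'2^{-i}$. Summing over such pairs gives
$$\kappa\{\operatorname{dist}\le2^{-i}\}\le C2^{-id}\nu_i(P),\qquad \iint_{\operatorname{dist}\le C'2^{-i}}G\le C2^{-id}\nu_i(P). \tag{3}$$

Suppose $2^{-i-1}<\operatorname{dist}(x,x')\le2^{-i}$ with $i<j$. Lemma 4.1 and the second inequality in (3) give $\mathbb E\,G(hx,hx')\le C\nu_i(P)$.

Suppose instead that $\operatorname{dist}(x,x')\le2^{-j}$. We have $2G(y,y')\le G(y,y)+G(y',y')$ and $\int G(y,y)\,dm=\nu_j(P)$. The one-point density bound gives $\mathbb E\,G(hx,hx')\le C\nu_j(P)$.

Integrating these bounds against $\kappa$, and using the first inequality in (3), proves (2).

Now let $P$ have exponent $\alpha$. The right side of (2) is at most $C\sum_{i\le j}2^{i(d-2\alpha)}$. There are two cases.

- If $2\alpha\le d$, then Markov's inequality and the Borel–Cantelli lemma show that $PUP$ almost surely has exponent $3\alpha/2$. Fix such a parameter, replace $P$ by $(PUP)^*(PUP)$, and repeat.
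- If $2\alpha>d$, then $\liminf_j\nu_j(PUP)<\infty$ almost surely. Since $\Pi_j\to\mathrm{Id}$ strongly, $PUP$ is Hilbert–Schmidt.

The number of repetitions depends only on $d$ and on the exponent from Step 1. This gives the bound on the reach. ∎

### 4.3 Invariant sets

**Proposition 4.3.** *If $X\ne\Lambda$, the parameters can be chosen so that no set $E\subset X$ of positive measure satisfies $h_nE=E$ mod $0$ for all $n$.*

*Proof.* Apply Proposition 4.2 to get a Hilbert–Schmidt admissible operator $P$. If $h_nE=E$ mod $0$ for all fixed indices, then $U_n1_E=U_n^*1_E=1_E$, and so $P1_E=1_E$. The fixed space of $P$ is finite-dimensional. It therefore contains only finitely many indicator functions.

For each such $E$ of positive measure, let $F$ be the support of $m|_E$. Since $\Lambda$ is connected and $F\neq\Lambda$, the set $F$ has a boundary point $p$.

Take an unused index $n$. The set of small $t$ with $h_{n,t}F=F$ is closed. It has empty interior: if $t_0$ belongs to it, choose $x\in F$ with $h_{n,t_0}x=p$. The map $t\mapsto h_{n,t}x$ is a submersion, so it takes values outside $F$ arbitrarily near $t_0$.

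Choose $t_n$ outside these finitely many nowhere dense sets. ∎

**Proposition 4.4 (local ergodicity).** *Let $X_0\subset\operatorname{int}X$ be compact and connected. The parameters can be chosen so that the following holds. If $E\subset\Lambda$ is measurable and $1_E\circ h_n=1_E$ a.e. on $X$ for all $n$, then $1_E$ is a.e. constant on a neighbourhood of $X_0$.*

*Proof.* Use $C^2$ charts in which $m$ is Lebesgue measure; they are obtained by integrating the density along one coordinate. Choose finitely many coordinate cubes $Q\subset X$ whose open concentric halves $\frac12Q$ cover $X_0$. Assign disjoint arithmetic progressions of indices to the cubes. It suffices to make $1_E$ constant on one $\frac12Q$, using its own progression.

Fix strictly decreasing concentric cubes $Q\supset Q_1\supset Q_2\supset\cdots$, all containing $\frac23Q$. At any stage, call $E\subset Q$ *invariant* if $1_E\circ h_n=1_E$ a.e. on $Q\cap h_n^{-1}Q$ for all indices of the progression fixed so far. The invariant sets form a $\sigma$-algebra.

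**Step 1: atoms.** Apply Proposition 4.2 with $Q$ in place of $X$. Start the progression so late that $P1=1$ on $Q_1$.

Multiplication by the indicator of an invariant set commutes with each $U_n$ and $U_n^*$, hence with $P$. So $P1_E=1_E$ on $Q_1$. For disjoint invariant sets $E_i$ of positive measure, this gives
$$\sum_i\frac{m(E_i\cap Q_1)}{m(E_i)}\le\|P\|_{HS}^2 .$$

It follows that the nonatomic part of the $\sigma$-algebra, together with the atoms of measure less than $\eta$, meets $Q_1$ in measure at most $C\eta$. In particular, the atoms cover $Q_1$ mod $0$. Let $\mathcal F_\eta$ be the set of atoms of measure at least $\eta$. It has at most $C/\eta$ elements.

**Step 2: uniform regularity.** From now on, $\Pi_j$ is the conditional expectation on the dyadic subcubes of $Q_2$ of generation $j$. Take an unused index so large that the random map $h$ of Lemma 4.1 sends $Q_2$ into $Q_1$. For atoms $F,F'$ put
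$$Y_{F,F'}=\int_{Q_2}\psi\cdot(1_{F'}\circ h)\,dm,\qquad \psi=1_F-\Pi_j1_F .$$
Then
$$\mathbb E\,Y_{F,F'}^2=\iint\psi(x)\psi(x')\ \mathbb E\big[1_{F'}(hx)1_{F'}(hx')\big]\,dx\,dx' .$$

Let $s\ge2^{-j}$. Pairs of dyadic cells at distance less than $s$ contribute $O(s^d)$. The function $\psi$ has mean zero on each cell, so by Lemma 4.1(3) the other pairs contribute $O(s^{-4}2^{-j})$. Taking $s=2^{-j/6}$ and using $d\ge2$, we get $\mathbb E|Y_{F,F'}|\le C2^{-j/6}$, uniformly in $F$ and $F'$.

If $E$ is invariant, and is also invariant under $h$, then
$$\|1_E-\Pi_j1_E\|_{L^2(Q_2)}^2=\int_{Q_2}(1_E-\Pi_j1_E)(1_E\circ h)\,dm\le C\eta+\sum_{F,F'\in\mathcal F_\eta}|Y_{F,F'}| .$$
The right side does not depend on $E$. For $\eta=2^{-j/18}$, its expectation is $O(2^{-j/18})$. By Borel–Cantelli, we can fix the parameter of $h$ so that
$$\|1_E-\Pi_j1_E\|_{L^2(Q_2)}^2\le C2^{-j/20}\qquad\text{for all }j\text{ and all invariant }E. \tag{4}$$

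The new $\sigma$-algebra is coarser, so its atoms still cover $Q_1$. Let $Z\subset Q_2\times Q_2$ be the set of pairs lying in different atoms.

By (4), the pairs that lie in a common cell of generation $j$ and are separated by a given invariant $E$ have measure $O(2^{-j(d+1/20)})$. Let $E$ be a union of atoms, each chosen independently with probability $\frac12$. Averaging over $E$ gives the same bound for the pairs of $Z$ that lie in a common cell.

The pairs at distance at most $s$ that lie in different cells have measure $O(s^{d+1}2^j)$. Take $2^{-j}$ comparable to $s^{1-\gamma}$, with $\gamma>0$ small. For some $\beta>0$ we obtain
$$(m\times m)\big(Z\cap\{|x-x'|\le s\}\big)=O(s^{d+\beta}). \tag{5}$$
Moreover, $Z$ contains almost every pair in $Q_2\times Q_2$ that is separated by a given invariant set.

**Step 3: increasing $\beta$.** Take another random map $h$, with an unused index, that sends $Q_3$ into $Q_2$. Put
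$$Z'=\{(x,x')\in Z\cap(Q_3\times Q_3):\ (hx,hx')\in Z\}.$$
If an invariant set is also invariant under $h$, then $Z'$ contains almost every pair in $Q_3\times Q_3$ that it separates.

By Lemma 4.1 and (5), the probability that $(hx,hx')\in Z$ is $O(|x-x'|^\beta)$. So the expected measure of $Z'\cap\{|x-x'|\le s\}$ is $O(s^{d+2\beta})$. By Borel–Cantelli on dyadic $s$, we can fix $h$ so that $Z'$ satisfies (5) with $3\beta/2$ in place of $\beta$. After finitely many repetitions, $\beta>1$.

Let $E$ be invariant at this stage, and let $\rho_s$ be a standard mollifier at scale $s$. Then
$$\nabla(1_E*\rho_s)(x)=\int\big(1_E(x')-1_E(x)\big)\nabla\rho_s(x-x')\,dx' .$$
Its $L^1$ norm on $\frac12Q$ is $O(s^{-d-1}s^{d+\beta})$, which tends to $0$. So $1_E$ has zero distributional gradient on $\frac12Q$ and is constant there. ∎

Estimate (2) is in the spirit of Mattila's intersection theorems [Ma]. The last paragraph is a standard criterion for constancy; see [Br].

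## 5. Proofs of the theorems

We use one observation repeatedly. If an injective volume-preserving map $\sigma$ sends a set $R$ of finite measure into itself, then $\sigma R=R$ mod $0$. Consequently $1_R\circ\sigma=1_R$ a.e. on the domain of $\sigma$.

### Proof of Theorem A

Put $\Lambda_0=\Lambda\cap M_0=\operatorname{int}A$. Hypothesis (H) holds throughout $\mathcal X$ if $\mathcal X$ is small. In case 1, identify the continuations of $\Lambda$ by a fixed tubular projection. We now write $f$ for an arbitrary element of $\mathcal X$.

**Confinement.** Let $x\in\Lambda$ with $\varrho(x)\ne0$. The zero set of $\varrho|_\Lambda$ is invariant and regular. So $\varrho(g^jx)$ has constant sign, and $|\varrho(g^jx)|\ge c\mu^{-|j|}$.

Since $\lambda<\mu^{-1}$, a point on either fibre of $x$ lies in the invariant set $M_0$ if and only if $x$ does. Hence every scattering map sends points of $\Lambda_0$ into $A$. Being open, it sends them into $\Lambda_0$. The same holds for inverses of scattering maps. Also $\zeta(\Lambda_0)\subset M_0$.

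**A residual property.** For nonempty open sets $O,O'\subset\Lambda_0$, consider the condition

$(*)$ there are a transverse homoclinic point $z$ and $l\in\mathbb Z$ with $z^-\in O$ and $g^lz^+\in O'$.

This condition is open in $\mathcal X$. We show that it is dense.

Choose a compact connected set $X_0\subset\Lambda_0$ meeting both $S(O)$ and $O'$, and a compact neighbourhood $X\subset\Lambda_0$ of $X_0$. Apply Proposition 3.1 with $K=A$ and with supports in $M_0$. Here $A_1=A$. Choose the parameters by Proposition 4.4. All the maps $f_N$ lie in a prescribed neighbourhood of $f$ in $\mathcal X$.

Let $R$ be the smallest set containing $S(O)$ that is forward invariant under $g$, $S$ and all the $S_n$. It is open. By confinement, applied to the $f_N$, each of these maps is an injective volume-preserving self-map of $\Lambda_0$. So each preserves $1_R$ a.e. on $\Lambda_0$.

For large $n_0$ we have $h_n(X)\subset\Lambda_0$. The identity $S_n=Sg^nSh_n$ then gives $1_R\circ h_n=1_R$ a.e. on $X$. By Proposition 4.4, $R$ has full measure near $X_0$. In particular it meets $O'$.

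Thus a finite word in $g$, $S$ and the $S_n$, beginning with $S$, takes a point of $O$ into $O'$. For large $N$ this is a pseudo-orbit of $f_N$. Lemma 2.2 gives $(*)$ for $f_N$, which proves density.

Letting $O,O'$ run through a countable base, we obtain a residual set of maps that satisfy $(*)$ for all $O,O'$.

**Itineraries.** Fix such a map $f$. The open sets
$$V_i=\{z:\ \operatorname{dist}(f^jz,g^jx_i)<\epsilon_i\ \text{ for }0\le j\le n_i\}$$
all meet $\Lambda_0$. Call an open set $\mathcal O\subset M$ *good* if it contains a transverse homoclinic point with $z^\pm\in\Lambda_0$.

Let $\mathcal O$ be good, and let $V\subset M$ be an open set meeting $\Lambda_0$. We claim that $\mathcal O\cap f^{-N}V$ is good for some arbitrarily large $N$.

Take a small channel $\zeta_1$ inside $\mathcal O$, with scattering map $\sigma_1$. By $(*)$, there are a channel $\zeta_2$ and a point $y$ in the range of $\sigma_1$ such that the $g$-orbit of $\sigma_2(y)$ meets $V$. Move $y$ slightly so that $\sigma_2(y)$ is recurrent. Then $f^l\zeta_2(y)\in V$ for some $l>0$. Lemma 2.2 with $k=2$ proves the claim.

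Property $(*)$ for all $O,O'$ is symmetric under time reversal. So the claim also holds with $N$ negative and arbitrarily large in absolute value.

Apply the claim successively to $V_0,V_{-1},V_1,V_{-2},\dots$. At each step, shrink to a good set whose closure is compact and contained in the previous good set. Any point in the intersection of these sets has the required orbit. Taking the $x_i$, $i\geq0$, dense in $A$ and $\epsilon_i\to0$ gives the last assertion. ∎

### Proof of Theorem B

Put $O=\mathcal O\cap\Lambda$, $A=\bigcap_{j\in\mathbb Z}g^jK$ and $X=A\cap S^{-1}A$. Apply Proposition 3.1, and choose the parameters by Proposition 4.3. If $X$ is empty, put $f_N=f$.

We claim that some $f_N$ has a pseudo-orbit from $O$ to $\Lambda\setminus K$. Suppose not, and let $R_N$ be the set of points reached from $O$ by pseudo-orbits of $f_N$. It is an open subset of $K$, forward invariant under $g$ and $S$.

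Since $gR_N$ has full measure in $R_N$, the closure of $R_N$ is $g$-invariant. Hence $R_N\subset A$, and then $R_N\subset X$.

All words in $g$, $S$ and the $S_n$ are therefore defined on $O$. The union $R$ of their images is a nonempty open subset of $X$. Each generator maps $R$ onto itself mod $0$, and so does $h_n=(Sg^nS)^{-1}S_n$. This contradicts Proposition 4.3 and proves the claim.

For such an $f_N$, take a pseudo-orbit from $O$ to $\Lambda\setminus K$ with the fewest scattering steps. If there are none, it is a true orbit and we are done.

Otherwise let $x_1,\dots,x_k$ be the points at which scattering maps are applied. By minimality, each $x_i$ has a neighbourhood whose forward $g$-orbit stays in $K$. So almost every point near $x_i$ is recurrent in both directions.

The set $\bigcap_{j\ge0}g^{-j}K$ is forward invariant and has finite measure, so it is invariant mod $0$. Hence almost every point outside $K$ has infinitely many forward iterates outside $K$.

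Move the pseudo-orbit slightly, so that $x_1$ is backward recurrent and the final point has infinitely many forward iterates outside $K$. Then a backward iterate of $\zeta_1(x_1)$ lies in $\mathcal O$, and a forward iterate of $\zeta_k(x_k)$ is within $\epsilon$ of $\Lambda\setminus K$. Lemma 2.2, applied to $f_N$, gives the required orbit. ∎

### Proof of Theorem C

Apply Proposition 3.1 with $K=A$ and $X=A'$. Choose the parameters by Proposition 4.4, where $X_0\subset\operatorname{int}A'$ is a sub-annulus containing all the $T_i$ in its interior. Take $n_0$ so large that $h_n(A')\subset\operatorname{int}A\cap S^{-1}(\operatorname{int}A)$.

We use the generators $g$, $S|_{\operatorname{int}A}$ and $S_n|_{\operatorname{int}A'}$. Each is a symplectic embedding homotopic to the inclusion.

Each generator is also exact. Write $\omega=d\xi$. By (1) and Stokes' theorem, projecting a loop along stable or unstable fibres preserves $\oint\xi$. So do $f$ and the $\varphi_{n,t}$.

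For an essential simple closed curve $c$, let $c^\downarrow$ be the open region below it. A generator $\sigma$ defined along a smooth such curve preserves its two sides, and $m(\sigma(c)^\downarrow)=m(c^\downarrow)$. In particular $\sigma(c)$ meets $c$.

**Claim.** *An open set $R$ that contains $T_i$ and is forward invariant under the generators meets $T_{i+1}$.*

We adapt Moeckel's area argument [Mo]. Suppose $R$ misses $T_{i+1}$, and say $T_{i+1}$ lies above $T_i$. Let $\mathcal C$ be the family of smooth essential simple closed curves in $R$ that lie strictly between the two circles. It is nonempty.

Let $c\in\mathcal C$, and let $c'\subset R$ be any essential simple closed curve below $T_{i+1}$. Then some curve of $\mathcal C$ lies above both: take one just above the upper frontier of $c\cup c'$. Hence $E=\bigcup_{c\in\mathcal C}c^\downarrow$ is the union of an increasing sequence $c_l^\downarrow$, with $c_l\in\mathcal C$.

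For a generator $\sigma$, the curve $\sigma(c_l)$ lies in $R$ and meets $c_l$. It therefore lies below $T_{i+1}$, and so $\sigma(c_l)^\downarrow\subset E$. These regions increase, and their union has measure $m(E)$. Thus $1_E\circ\sigma=1_E$ a.e. on the domain of $\sigma$.

It follows that $1_E\circ h_n=1_E$ a.e. on $A'$. But $E$ contains everything below $T_i$ and nothing above $T_{i+1}$. This contradicts Proposition 4.4 and proves the claim.

Let $V_i$ be the $\epsilon$-neighbourhood of $T_i$ in $M$, and put $R_1=V_1\cap\Lambda$. Let $R_{i+1}$ be the set of points of $V_{i+1}$ reached from $R_i$ by words in the generators.

If $R_i\supset T_i$, then $R_{i+1}$ meets $T_{i+1}$ by the claim. A transitive circle homeomorphism is minimal, so $R_{i+1}\supset T_{i+1}$ whenever $i+1<k$. Hence $R_k\ne\emptyset$.

For large $N$, some pseudo-orbit of $f_N$ therefore visits $V_1,\dots,V_k$ in order. Corollary 2.3 completes the proof. ∎
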